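# The Herring–Flicker exchange law and the Heisenberg antiferromagnet from the Coulomb Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singlet–triplet splitting of the hydrogen molecule at large nuclear distance $R$ is $\gamma R^{5/2}e^{-2R}$, with the constant predicted by Herring and Flicker in 1964. The relative error is $O(R^{-1})$ up to logarithms, so the disputed term of order $R^2e^{-2R}$ vanishes. For any fixed number of widely separated hydrogen atoms, in any geometry, we prove that the low-energy Coulomb Hamiltonian is the Heisenberg antiferromagnet with these couplings.

## 1. Introduction and results

Place $N\ge2$ protons at $y_1,\dots,y_N\in\mathbb R^3$. Put $R_{ij}=|y_i-y_j|$ and $R=\min_{i\ne j}R_{ij}$. The Hamiltonian of $N$ electrons is
$$H=-\tfrac12\Delta+V,\qquad V=-\sum_{i,k}\frac1{|x_i-y_k|}+\sum_{i<j}\Big(\frac1{|x_i-x_j|}+\frac1{R_{ij}}\Big).$$
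The physical space is $\mathcal H_F=\bigwedge^N L^2(\mathbb R^3;\mathbb C^2)$. Define
$$J(R)=\gamma R^{5/2}e^{-2R},\qquad \gamma=4\sqrt\pi\int_0^1s^{3/2}(2-s)^{1/2}e^{-s}\,ds=1.63657\ldots$$

### Previous results

For $N=2$, let $\Delta E(R)$ be the lowest triplet energy minus the lowest singlet energy. The Heitler–London approximation gives the wrong sign for $\Delta E$ at large $R$ [He]. Herring and Flicker [HF], correcting Gor'kov and Pitaevskii [GP], formally derived
$$\Delta E=J(R)+O(R^2e^{-2R}).$$
Both the leading term and the remainder have been disputed.

- Burrows, Dalgarno and Cohen [BDC] obtained $0.3017\,R^3e^{-2R}$ instead.
- The high-precision numerics of Siłkowski and Pachucki [SP] support the power $5/2$, with fitted constant $1.663(14)$. These authors stress that the derivations are not rigorous and that the predicted constant might be wrong.
- Assuming the Herring–Flicker constant, [SP] fit a further term $-0.66(7)R^2e^{-2R}$. They note that this contradicts a formal calculation of Andreev, in which the next term has order $R^{3/2}e^{-2R}$ (see [SP, §VI]).

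Rigorous results for the many-electron Hamiltonian give the van der Waals law [AS] and the asymptotic series in $1/R$ [MS]. Neither detects the splitting. Sharp splitting asymptotics are known for the one-electron ion $\mathrm H_2^+$ [Ha]. For the Hartree model there are two-sided bounds on the mean-field gap, which differ by a power of $R$ [Ca].

Herring [He] argued that widely separated atoms are described by a Heisenberg model. The rigorous derivations I know start from the Hubbard lattice model; see, for example, [Mi]. To my knowledge, neither the Herring–Flicker law nor this Heisenberg limit has been proved for $H$.

### New results

**Theorem 1.** There is a constant $C$ such that, as $R\to\infty$,
$$\Delta E(R)=\gamma R^{5/2}e^{-2R}\Big(1+O\big(R^{-1}(\log R)^C\big)\Big).$$

Thus the Herring–Flicker formula holds and the $R^3$ law is false. The coefficient of $R^2e^{-2R}$ is zero, as Andreev claimed.

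Let $\mathbf s_i$ be the spin-$\frac12$ operators on $\mathcal S=(\mathbb C^2)^{\otimes N}$.

**Theorem 2.** For each $N\ge2$ there are $C,g,R_0>0$ with the following property. For every configuration with $R\ge R_0$ there are a number $E=-N/2+O(R^{-2})$ and an isometry $\mathcal U$ from $\mathcal S$ onto the spectral subspace of $H|_{\mathcal H_F}$ for $(-\infty,E+g)$. This isometry commutes with spin rotations, and
$$\Big\|\,\mathcal U^*H\,\mathcal U-E-\sum_{i<j}J(R_{ij})\big(\mathbf s_i\cdot\mathbf s_j+\tfrac14\big)\Big\|\le C R^{3/2}(\log R)^Ce^{-2R}.$$

**Corollary 3.** Let $Y\subset\mathbb R^3$ be a finite set with minimal distance $1$. Suppose that its unit-distance graph is connected and bipartite, with parts $A$ and $B$. For protons at $RY$ and all large $R$, the ground states of $H|_{\mathcal H_F}$ form a single multiplet of total spin $\frac12\big||A|-|B|\big|$.

For example, large pieces of the square lattice with edge midpoints added give neutral Coulomb systems with ground-state spin $(\frac16+o(1))N$. Here $R$ must be large depending on $N$; no uniformity in $N$ is claimed.

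### Method

Anapolitanos and Sigal [AS] reduce $H$ to the span of the permuted, cut-off products of atomic ground states. A stability bound controls the complement, and neutrality controls the interaction. We use this idea to compute the couplings between different permutations, which are error terms in [AS].

We also borrow the filling of wells from Helffer and Sjöstrand [HS], and the transport equation and surface integral from [He, GP, HF]. The two main new steps are as follows.

1. Neutrality makes the solution of the transport equation $C^{1,1}$ on a flow-invariant region that reaches the exchange surface. The stability bound and positivity then show that cutting it off creates only a localized error.
2. A local comparison argument gives the next correction where two electrons pass each other. The corrections of relative order $R^{-1/2}$ cancel exactly.

### Notation

Constants $c,C>0$ depend only on $N$, and $R$ is large. We write $\tilde O(X)$ for a quantity bounded by $C(\log R)^CX$, and $\langle a\rangle=(1+|a|^2)^{1/2}$. Relations involving derivatives hold almost everywhere. Until Section 6, $H$ acts on $L^2(\mathbb R^{3N})$ with no symmetry restriction.

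Put
$$r_i=|x_i-y_i|,\quad n_i=\frac{x_i-y_i}{r_i},\quad d=\sum_ir_i,\quad n=\nabla d,\quad \Phi=\pi^{-N/2}e^{-d}.$$
Then $(H+N/2)\Phi=I\Phi$, where $I=\sum_{i<j}I_{ij}$ and
$$I_{ij}=\frac1{R_{ij}}+\frac1{|x_i-x_j|}-\frac1{|x_i-y_j|}-\frac1{|x_j-y_i|}.$$
Neutrality enters through the fact that **$I_{ij}=0$ if $x_i=y_i$ or $x_j=y_j$**.

For a permutation $\alpha$, let $f_\alpha(x)=f(x_{\alpha(1)},\dots,x_{\alpha(N)})$. The triangle inequality gives
$$d+d_\alpha\ge D_\alpha:=\sum_i|y_{\alpha(i)}-y_i|.\tag{1}$$
For a transposition, $D_{(ij)}=2R_{ij}$. For every other $\alpha\ne\mathrm{id}$, $D_\alpha\ge3R$.

## 2. Stability and a localized state

We begin with the stability bound of [AS], in the form we need.

**Lemma 4.** There is $g>0$ with $4g\le3/8$ such that
$$H+\frac N2\ge4g\Big(1-\sum_\alpha|\Phi_\alpha\rangle\langle\Phi_\alpha|\Big)-\frac CR.\tag{2}$$

*Proof.* Choose $j_0,\dots,j_N$ on $\mathbb R^3$ with $\sum j_k^2=1$ and $|\nabla j_k|\le C/R$. For $k\ge1$, require that $j_k=1$ on $B(y_k,R/4)$ and $j_k=0$ outside $B(y_k,R/3)$. Apply the IMS localization formula with the products $\prod_ij_{k_i}(x_i)$.

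In each term, keep only the attraction of electron $i$ to nucleus $k_i$ (none if $k_i=0$) and the repulsion between electrons assigned to the same nucleus. This gives a lower bound, up to $C/R$.

If an electron is unassigned, the resulting operator is at least $-N/2+1/2$. If two electrons share a nucleus, it is at least $-N/2+c$, because $\mathrm H^-$ has energy strictly above $-1$. Indeed, otherwise the spectral gap of hydrogen would force a minimizing sequence to converge to the product of ground states, whose repulsion is positive.

In the remaining cases the operator is at least $-N/2+\frac38(1-|\Phi_\alpha\rangle\langle\Phi_\alpha|)$ for the corresponding $\alpha$. The cutoff changes $\Phi_\alpha$ by $O(e^{-cR})$ in norm. Summing proves (2). ∎

Let $w$ be the indicator of $\{d\le L\}$, and set
$$K=H+\sum_\alpha w_\alpha .$$
The large constant $L=L(N)$ is fixed in the proof of Proposition 7. We have
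$$|\Phi_\alpha\rangle\langle\Phi_\alpha|\le2w_\alpha+2\|(1-w)\Phi\|^2.$$
For large $L$ and $R$, (2) therefore gives
$$K+N/2\ge3g,\qquad K-w+N/2\ge3g-4g|\Phi\rangle\langle\Phi|.$$

On $\{d\le R/2\}$ we have $|I|\le Cd/R^2$. On the complement, $I\Phi$ has exponentially small norm by Hardy's inequality. Hence $\|(K-w+N/2)\Phi\|\le CR^{-2}$. By the spectral theorem, $K-w$ has a simple lowest eigenvalue $E$, with a real normalized eigenfunction $\varphi$, and
$$|E+N/2|+\|\varphi-\Phi\|\le CR^{-2}.\tag{3}$$
Since $K$ commutes with permutations, we have
$$K-E\ge2g,\qquad (K-E)\varphi_\alpha=w_\alpha\varphi_\alpha.\tag{4}$$

**Lemma 5.**

(a) Suppose $(H+h)\psi=f$ weakly in a unit ball $B$, with $|h|\le C$. On the concentric ball of radius $\frac12$,
$$|\psi|+|\nabla\psi|\le C\big(\|\psi\|_{L^2(B)}+\|f\|_{L^\infty(B)}\big).$$

(b) The operator $G=(K-E)^{-1}$ preserves positivity. There is $\kappa_0>0$ such that, for bounded $f$ of compact support,
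$$|Gf(x)|\le C\sup_{x'}e^{-\kappa_0|x-x'|}|f(x')|.$$

*Proof.* (a) We remove the cusps as in [HHS]. Let $k(a)=|a|-\langle a\rangle$ and
$$F=-\sum_{i,j}k(x_i-y_j)+\tfrac12\sum_{i<j}k(x_i-x_j).$$
The functions $F$, $\nabla F$ and $V-\frac12\Delta F$ are uniformly bounded. So $e^{-F}\psi$ solves an equation with principal part $-\frac12\Delta$ and uniformly bounded coefficients. The claim follows from interior $C^1$ estimates [GT, Chs. 8–9].

(b) Positivity follows from the Feynman–Kac formula. For the bound we use the Combes–Thomas argument [CT]. Put $\psi=Gf$ and $h=e^{-2\kappa_0|\cdot-x|}$, with $2\kappa_0^2\le g$. Then
$$\operatorname{Re}\langle h\psi,hf\rangle=\langle h\psi,(K-E)h\psi\rangle-\tfrac12\|\psi\nabla h\|^2\ge g\|h\psi\|^2.$$
Thus $\|h\psi\|\le\|hf\|/g$, and (a) finishes the proof. ∎

Within unit distance of $\{d\le L\}$ we have $(H-E)(\varphi-\Phi)=O(R^{-2})$ pointwise. By (3) and Lemma 5(a),
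$$|\varphi-\Phi|\le CR^{-2}\quad\text{on }\{d\le L\}.\tag{5}$$

## 3. The localized state up to the exchange surface

Define
$$m=\min_{i\ne j}\min\{|x_i-x_j|,\,|x_i-y_j|\},\qquad \mu=R-d+\frac m5,\qquad\Omega=\{\mu>1\}.$$
Since $R-d\le m\le R+d$, on $\Omega$ we have
$$d\le\tfrac32R,\qquad\mu\le\tfrac65m,\qquad\mu\le\tfrac65R.\tag{6}$$

Let every electron move to its own nucleus at unit speed and then stop:
$$x_i(t)=y_i+(r_i-t)_+\,n_i.$$
The function $m$ is 1-Lipschitz for the norm $\sum_i|x_i|$. For $0\le t\le\max_i r_i$,
$$\sum_i|x_i(t)-x_i|=d(x)-d(x(t))\ge t.$$
Consequently, for $x\in\Omega$ and these $t$,
$$\mu(x(t))\ge\mu(x)+\tfrac45t,\qquad m(x(t))\ge\tfrac23(\mu(x)+t).\tag{7}$$
In particular, $\Omega$ is invariant under this flow. On $\Omega$ put
$$S(x)=\int_0^\infty I(x(t))\,dt,\qquad U=\Phi e^{-S}.$$
The integrand vanishes for $t\ge\max_ir_i$. We will also use the weights
$$p_{ij}=\Big(1+\frac{\min(r_i,r_j)}{\langle x_i-x_j\rangle}\Big)^{-1/2}\le1.$$

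**Lemma 6.** The function $S$ belongs to $C^{1,1}_{\rm loc}(\Omega)$, and for all $i\ne j$,
$$n\cdot\nabla S=I,\qquad|\nabla S|\le C\mu^{-1},\qquad|\nabla^2S|\le C\mu^{-2},\qquad e^{-S}\le Cp_{ij}.$$
Moreover, $S\le C\log R$.

*Proof.* By (6) and (7),
$$|\nabla^kI(x(t))|\le C(\mu+t)^{-k-1}\qquad(k=0,1,2,\quad t\le\max_ir_i).$$
This gives $S\le C\log R$. Differentiation under the integral gives
$$\nabla_iS=\int_0^{r_i}Q_i(t)\,(\nabla_iI)(x(t))\,dt,\qquad Q_i(t)=1-\frac t{r_i}(1-n_i\otimes n_i).\tag{8}$$
Since $\|Q_i\|\le1$, the gradient bound follows.

Substituting $t=r_is$ shows that (8) is locally Lipschitz, because $r_i\,n_i\otimes n_i$ is Lipschitz. A derivative of (8) falls on the endpoint, on $Q_i$, or on $\nabla_iI$. The three contributions are bounded by constants times
$$\frac1{(\mu+r_i)^2},\qquad\int_0^{r_i}\frac{t\,dt}{r_i^2(\mu+t)^2},\qquad\int_0^\infty\frac{dt}{(\mu+t)^3}.\tag{9}$$
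Each is at most $\mu^{-2}$. Differentiating $S(x(t))$ at $t=0$ gives $n\cdot\nabla S=I$.

For the bound on $e^{-S}$, take a pair with $r_i\le r_j$. By neutrality, $I_{ij}(x(t))=0$ for $t\ge r_i$, so let $t\le r_i$. Since $r_i\le3R/4$, we have $|x_i(t)-y_j|\ge R/4\ge r_i/3$.

The distance $s=|x_j(t)-y_i|$ satisfies both $s\ge m(x(t))$ and $s\ge R-d(x(t))+r_i-t$. Therefore
$$\tfrac65s\ge\mu(x(t))+r_i-t\ge\tfrac45r_i.$$
Finally, $|x_i(t)-x_j(t)|\le|x_i-x_j|+2t$. These three bounds give
$$\int_0^\infty I_{ij}(x(t))\,dt\ge\tfrac12\log\Big(1+\frac{2r_i}{|x_i-x_j|}\Big)-\frac92.$$
Summing over pairs proves the claim. ∎

Introduce
$$\mathcal M=-\tfrac12\Delta+(n+\nabla S)\cdot\nabla,\qquad q=\tfrac12\Delta S-\tfrac12|\nabla S|^2-(E+N/2).$$
By Lemma 6, (3) and (6), on $\Omega$ we have
$$(H-E)(Uf)=U(\mathcal M+q)f,\qquad|q|\le C\mu^{-2}.\tag{10}$$

**Proposition 7.** There is $\kappa\in(0,\frac16]$ such that, for all $i\ne j$,
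$$|\varphi|+|\nabla\varphi|\le Cp_{ij}\,e^{-R-\kappa(d-R)}\quad\text{on }\{d\ge R-1\},\tag{11}$$
$$|\varphi-U|\le CU/\mu+Ce^{-R-\kappa m}\quad\text{on }\{\mu\ge C\}.\tag{12}$$

*Proof.* **A barrier.** Let $m_\ell$ be a mollification of $m$ at scale $\ell$, and put
$$\lambda=R-\sum_i(\ell^2+r_i^2)^{1/2}+m_\ell/5.$$
Then $|\lambda-\mu|\le C\ell$, $|\nabla\lambda|\le C$ and $|\Delta\lambda|\le C/\ell$.

Each distance in the definition of $m$ involves at most two electrons. Hence $\sum_i|\nabla_im|\le2$, and the same holds for $m_\ell$. It follows that
$$\tfrac12\Delta\lambda-n\cdot\nabla\lambda\ge\max_i\frac{r_i}{(\ell^2+r_i^2)^{1/2}}-\frac25-\frac C\ell.$$
Fix $\ell$, and then $L$, so large that the right side is at least $\frac12$ on $\{d>L\}$.

For a large constant $\Lambda$, the set $\{\lambda\ge\Lambda\}$ lies in $\Omega$. On this set $\lambda\asymp\mu$ and
$$(\mathcal M+q+w)\frac1\lambda=\frac{\frac12\Delta\lambda-n\cdot\nabla\lambda}{\lambda^2}+\frac w\lambda+O(\lambda^{-3})\ge\frac1{4\lambda^2}.\tag{13}$$
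On $\{d\le L\}$, the last inequality holds because $w/\lambda$ dominates.

**Comparison.** Let $\theta$ be a smooth nondecreasing function of $\lambda$, equal to $0$ for $\lambda\le\Lambda$ and to $1$ for $\lambda\ge\Lambda+1$. The functions
$$\psi_\pm=\theta U(1\pm A/\lambda)$$
belong to $H^2(\mathbb R^{3N})$. By (1) and (6), $w_\alpha=0$ on $\Omega$ for $\alpha\ne\mathrm{id}$. Also $\theta=1$ on $\{d\le L\}$. So (4) and (10) give
$$(K-E)(\psi_\pm-\varphi)=\theta U\Big[q\pm A(\mathcal M+q+w)\frac1\lambda\Big]+w(U-\varphi)+f_\pm,$$
where $f_\pm$ collects the terms containing derivatives of $\theta$.

On $\{d\le L\}$ we have $S=O(R^{-2})$. Together with (5), this gives $|U-\varphi|\le CU\lambda^{-2}$ there. By (13), we can therefore fix a constant $A$ such that
$$\pm(K-E)(\psi_\pm-\varphi)\ge-Cf,\qquad f=U\,1_{\{\Lambda\le\lambda\le\Lambda+1\}}.$$
Since $G$ preserves positivity,
$$|\varphi-\theta U|\le A\theta U/\lambda+C\,Gf.\tag{14}$$

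**The cutoff error.** On the support of $f$ we have $d-R=m/5+O(1)$. For $\kappa\le\frac16$, Lemma 6 then gives
$$f\le Ce^{-R}W,\qquad W=p_{ij}\,e^{-\kappa(|d-R|+m)}.$$
Now $p_{ij}(x')\le C\langle x-x'\rangle^{1/2}p_{ij}(x)$, and $d,m$ are Lipschitz. For small $\kappa$ it follows that $W(x')\le Ce^{\kappa_0|x-x'|}W(x)$.

Lemma 5(b) yields $Gf\le Ce^{-R}W$. Inserting this in (14) gives (12), as well as the bound on $|\varphi|$ in (11) on the larger set $\{d\ge R-1-N\}$. Lemma 5(a) gives the gradient bound. ∎

## 4. The region where two electrons pass

In this section assume
$$D:=R_{12}\le R+C_1\log R,\qquad C_1=3N/\kappa.\tag{15}$$
Take $y_1=0$ and $y_2=D\mathbf e$ with $|\mathbf e|=1$. For $i=1,2$ write $x_i=z_i\mathbf e+\rho_i$ with $\rho_i\perp\mathbf e$. Put
$$u=x_2-x_1,\quad\zeta=z_2-z_1,\quad\eta=|u|+\zeta,\quad v=n_1-n_2,\quad\partial=\partial_{z_1}-\partial_{z_2}.$$

The exchange surface is $\Sigma=\{z_1=z_2\}$. On it we write $z=z_1=z_2$ and
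$$Z=\min(z,D-z),\qquad\sigma^2=z(D-z)/D.$$
With $b=(\log R)^2$, define
$$\mathcal G=\Big\{x\in\Sigma:\ Z\ge R^{1/3},\ \ |\rho_1|,|\rho_2|\le\tfrac12b\sqrt Z,\ \ |u|\ge2b^3,\ \ r_k\le b\ (k\ge3)\Big\}.$$
This set is invariant under the exchange $x\mapsto x^*=(x_2,x_1,x_3,\dots,x_N)$. Finally, set
$$\omega=\varphi/U,\qquad\varepsilon=\eta^{-2}+Z^{-1}.$$
We will often use $\eta^{-1}Z^{-1/2}\le\varepsilon$.

**Lemma 8.** On $\mathcal G$,
$$\omega=1+\frac1{4|u|}+\tilde O(\varepsilon),\qquad\nabla\omega=\tilde O(\varepsilon),\qquad\partial S=\frac1{|u|}+\tilde O(\varepsilon).$$

*Proof.* Fix $z$ with $Z\ge R^{1/3}$. Throughout this proof $z$ and $Z$ are constants. Put $\xi=z_1+z_2-2z$, and let $\mathcal T\subset\mathbb R^{3N}$ be the bounded open set given by
$$|\xi|<\tfrac Z4,\quad-b<\zeta<\tfrac Z4,\quad|\rho_1|,|\rho_2|<b\sqrt Z,\quad|u|>b^3,\quad r_k<2b\ (k\ge3).$$

**Step 1: a first estimate.** On $\overline{\mathcal T}$ we have $z_i,\,D-z_i\ge3Z/4$ for $i=1,2$. Also $|u|\le Z/3$ and $d=D-\zeta+O(b^2)$. Each $y_k$ with $k\ge3$ is at distance at least $R-D/2$ from the segment $[y_1,y_2]$. Hence
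$$m=|u|,\qquad\mu\asymp\eta\asymp|u|,\qquad b^3/2\le\eta\le Z.$$
Lemma 6 gives $U\ge e^{-R-Cb^2}$. All the $w_\alpha$ vanish on $\overline{\mathcal T}$, so (10) and (12) give
$$(\mathcal M+q)\omega=0,\qquad|\omega-1|\le C/\eta.\tag{16}$$

**Step 2: derivatives of $S$.** Along a trajectory starting in $\mathcal T$, for $t\le\max_ir_i$, every distance in $I$ other than $|x_1-x_2|$ is at least $c(Z+t)$. For example,
$$|x_2(t)-y_1|\ge D-(r_2-t)_+\ge\min(D,Z/2+t).$$
Distances involving an index $k\ge3$ are at least $R/3$. By (7), $|x_1(t)-x_2(t)|\ge c(Z+t)$ as well once $t\ge Z/2$.

For $t\le Z/2$ we have $x_2(t)-x_1(t)=u+tv$. Formulas (8) and (9), with $Z$ in place of $\mu$, therefore show that
$$S-\int_0^{Z/2}\frac{dt}{|u+tv|}$$
has gradient $O(Z^{-1})$ and Hessian $O(Z^{-2})$.

The integral is explicit:
$$\int_0^T\frac{dt}{|u+tv|}=F(u,v)-F(u+Tv,v),\qquad F(u,v)=-\frac1{|v|}\log\frac{|u|+u\cdot v/|v|}Z.\tag{17}$$
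On $\mathcal T$ we have $v=2\mathbf e+\tilde O(Z^{-1/2})$ and $|\nabla^jv|\le CZ^{-j}$ for $j=1,2$. Also $|u+Zv/2|\asymp Z$.

For $v$ near $2\mathbf e$, $u\cdot\mathbf e\ge-|u|/2$ and $1\le|u|\le2Z$, we have $\partial_u^j\partial_v^kF=\tilde O(|u|^{-j})$ for $j,k\le2$. Furthermore, $F(u,2\mathbf e)=-\frac12\log(\eta/Z)$ is harmonic. The chain rule gives
$$\nabla S=-\frac{\nabla\eta}{2\eta}+\tilde O(\varepsilon),\qquad\Delta S=\tilde O(\varepsilon/\eta).\tag{18}$$
Since $\partial\eta=-2$ on $\Sigma$, this proves the formula for $\partial S$.

**Step 3: the correction.** Direct calculation gives
$$|\nabla\eta|^2=\frac{4\eta}{|u|},\qquad\Delta\eta=\frac4{|u|},\qquad n\cdot\nabla\eta=-\frac{2\eta}{|u|}+\tilde O(Z^{-1/2}).$$
With (18), we obtain
$$q=-\frac1{2\eta|u|}+\tilde O(\varepsilon/\eta),\qquad\mathcal M\frac1{4\eta}=\frac1{2\eta|u|}+\tilde O(\varepsilon/\eta).$$
By (16), the function $h=\omega-1-1/(4\eta)$ therefore satisfies
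$$\mathcal Mh=\tilde O(\varepsilon/\eta),\qquad|h|\le C/\eta.\tag{19}$$

**Step 4: comparison.** Since $|\nabla S|\le C/\eta$ and $\eta\ge b^3/2$, both $\mathcal M\eta$ and $\mathcal M\zeta$ are at most $-\frac32$. Hence
$$\mathcal M\eta^{-1}\ge\eta^{-2},\qquad\mathcal M\eta^{-2}\ge\eta^{-3},\qquad\mathcal M\log(Z/\eta)\ge\eta^{-1}.$$
So $B_0=\eta^{-2}+Z^{-1}(1+\log(Z/\eta))$ satisfies
$$\mathcal MB_0\ge\varepsilon/\eta,\qquad\varepsilon\le B_0=\tilde O(\varepsilon).$$

To control the boundary we add
$$B_1=\frac{\xi^2}{Z^2}+e^{-\zeta-b}+e^{-2b}\sum_{k\ge3}\cosh r_k+e^{-b}(e^{f_1}+e^{f_2}),$$
where
$$f_i=\Big(1+\frac{|\rho_i|^2}Z\Big)^{1/2}+A\Big(\frac1\eta-\frac\zeta Z\Big).$$
We check its four kinds of terms.

- Since $n\cdot\nabla\xi=\tilde O(Z^{-1})$, we have $\mathcal M(\xi^2/Z^2)=\tilde O(1/(Z\eta))$.
- We have $\mathcal Me^{-\zeta}=e^{-\zeta}(-\mathcal M\zeta-1)\ge0$.
- We have $\mathcal M\cosh r_k\ge(1-C/\eta-1/r_k)\sinh r_k-\frac12\cosh r_k\ge-C$.
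- Since $n_i\cdot\rho_i\ge0$, we have $\mathcal Mf_i\ge(A-C)\varepsilon$. Also $|\nabla f_i|^2\le C\varepsilon+CA^2\varepsilon^2$. For a large constant $A$, it follows that $\mathcal Me^{f_i}=e^{f_i}(\mathcal Mf_i-\frac12|\nabla f_i|^2)\ge0$.

Thus $\mathcal MB_1\ge-b^C\varepsilon/\eta$.

On the boundary faces $\zeta=Z/4$ and $|u|=b^3$, (19) gives $|h|\le Cb^3B_0$. On all other faces, $B_1\ge c$. The maximum principle [GT, Ch. 9] now yields
$$|h|\le b^{C'}B_0+CB_1\quad\text{in }\mathcal T$$
for a sufficiently large constant $C'$.

The unit ball around a point of $\mathcal G$ with the given $z$ lies in $\mathcal T$, and $B_1\le CZ^{-2}$ on it. So $h=\tilde O(\varepsilon)$ on that ball. The interior gradient estimate for (19) gives $\nabla h=\tilde O(\varepsilon)$ at its centre. Since $\nabla\eta^{-1}=O(\varepsilon)$, the lemma follows. ∎

**Lemma 9.** On $\mathcal G$,
$$e^{-S(x)-S(x^*)}=a^2|u|\Big(1-\frac{|u|}{4\sigma^2}+\tilde O(Z^{-1})\Big),\qquad a=\frac{De^{-Z/D}}{(D-Z)\sqrt Z}.$$

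*Proof.* For $k\ge3$, each term of $I(x(t))$ involving atom $k$ is $O(R^{-1})$, and $I_{ik}(x(t))=0$ for $t\ge b$. Hence
$$S=\int_0^TI_{12}(x(t))\,dt+\tilde O(R^{-1}),\qquad T=\min(r_1,r_2)=Z+\tilde O(1).$$
For $t\le T$,
$$|x_1(t)-y_2|=D-z+t+\tilde O(1),\qquad|x_2(t)-y_1|=z+t+\tilde O(1).$$
The three terms of $I_{12}$ that involve nuclei thus contribute
$$\frac ZD-\log2-\log\frac D{D-Z}+\tilde O(Z^{-1}).$$

Put $\hat u=u/|u|$. We have $|v|=2+\tilde O(Z^{-1})$, $\hat u\cdot v=\tilde O(Z^{-1/2})$ and $|u+Tv|=2Z+\tilde O(1)$. By (17), the electron repulsion contributes
$$\tfrac12\log\frac{4Z}{|u|}-\tfrac14\hat u\cdot v+\tilde O(Z^{-1}).$$
Therefore
$$e^{-S}=a|u|^{1/2}\Big(1+\tfrac14\hat u\cdot v+\tilde O(Z^{-1})\Big).$$

The part of $v$ orthogonal to $\mathbf e$ is $\rho_1/z-\rho_2/(D-z)+\tilde O(Z^{-3/2})$. Since $u=\rho_2-\rho_1$ on $\Sigma$,
$$(\hat u\cdot v)(x)+(\hat u\cdot v)(x^*)=-|u|/\sigma^2+\tilde O(Z^{-3/2}).$$
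Multiplying the expansions at $x$ and $x^*$ proves the lemma. ∎

## 5. The exchange integrals

For $\alpha\ne\mathrm{id}$, define $\tau_\alpha=\langle\varphi_\alpha,w_\alpha\varphi\rangle$.

**Proposition 10.** For every transposition,
$$2\tau_{(ij)}=J(R_{ij})+\tilde O(R^{3/2}e^{-2R}).$$
For all other $\alpha\ne\mathrm{id}$, $\tau_\alpha=O(e^{-2R})$.

*Proof.* Let $\Theta$ be bounded and Lipschitz, equal to $0$ on $\operatorname{supp}w$ and to $1$ on $\operatorname{supp}w_\alpha$. Test the equations (4) for $\varphi_\alpha$ and $\varphi$ against $\Theta\varphi$ and $\Theta\varphi_\alpha$ respectively, and subtract. This gives the exact identity
$$\tau_\alpha=\tfrac12\int\nabla\Theta\cdot(\varphi\nabla\varphi_\alpha-\varphi_\alpha\nabla\varphi).\tag{20}$$

**Step 1: distant permutations.** Choose $\Theta$ to be a function of $d-d_\alpha$ that rises from $0$ to $1$ on $[-1,1]$. By (1), both $d$ and $d_\alpha$ exceed $D_\alpha/2-1$ on the support of $\nabla\Theta$. So (11) gives
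$$|\tau_\alpha|\le Ce^{-2R}\int_{d\ge D_\alpha/2-1}e^{-2\kappa(d-R)}\,dx\le CR^{3N}e^{-2R-\kappa(D_\alpha/2-R)}.$$
This is $O(e^{-2R})$ unless $\alpha=(ij)$ and $R_{ij}\le R+C_1\log R$. For larger $R_{ij}$ we also have $J(R_{ij})=O(e^{-2R})$. After relabelling, it remains to treat $\alpha=(12)$ under assumption (15).

**Step 2: reduction to $\mathcal G$.** In (20), let $\Theta$ be a function of $z_1-z_2$ tending to the Heaviside function. The function $\varphi$ is $C^1$ away from the Coulomb singularities, which meet $\Sigma$ in a null set. By (11) and dominated convergence, we may pass to the limit. Using also the exchange symmetry, we get
$$\tau_{(12)}=-\int_\Sigma\varphi(x^*)\,\partial\varphi(x)\;dz\,d\rho_1\,d\rho_2\,dx_3\cdots dx_N.\tag{21}$$

For every real $z$, including those with $Z<0$,
$$d(x)+d(x^*)-2D\ge X:=\sum_{i=1}^2\Big(\sqrt{Z^2+|\rho_i|^2}-Z\Big)+2\sum_{k\ge3}r_k.$$
By (11), the integrand in (21) is bounded by $Ce^{-2R}p_{12}(x)p_{12}(x^*)e^{-\kappa X}$. Note also that
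$$\int_{\mathbb R^2}e^{-\kappa(\sqrt{Z^2+|\rho|^2}-Z)}\,d\rho\le C\langle Z\rangle e^{-\kappa(|Z|-Z)}.$$
The complement of $\mathcal G$ in $\Sigma$ is covered by three sets.

- The set $Z<R^{1/3}$ contributes $O(Re^{-2R})$.
- Where $Z\ge R^{1/3}$ and some $|\rho_i|>\frac12b\sqrt Z$ or some $r_k>b$ with $k\ge3$, we have $X\ge cb$. The contribution is $O(e^{-2R})$.
- Where $Z\ge R^{1/3}$ and $|u|<2b^3$, we have $p_{12}(x)p_{12}(x^*)\le Cb^3/Z$. The $\rho_2$ and $\rho_1$ integrals give $O(b^6)$ and $O(Z)$. The contribution is $\tilde O(Re^{-2R})$.

**Step 3: evaluation.** On $\mathcal G$ we have $\partial d=v\cdot\mathbf e=2+\tilde O(Z^{-1})$. Lemma 8 gives
$$-\partial\varphi=U\big[\omega(\partial d+\partial S)-\partial\omega\big]=2U\Big(1+\frac3{4|u|}+\tilde O(\varepsilon)\Big).$$
Expanding $r_1$ and $r_2$ gives
$$\Phi(x)\Phi(x^*)=\frac{e^{-2D}}{\pi^2}\,\mathcal W\,\big(1+\tilde O(Z^{-1})\big),\qquad \mathcal W=e^{-(|\rho_1|^2+|\rho_2|^2)/(2\sigma^2)}\prod_{k\ge3}\frac{e^{-2r_k}}\pi.$$
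Combine these with Lemma 8 at $x^*$ and with Lemma 9:
$$-\varphi(x^*)\partial\varphi(x)=\frac{2a^2e^{-2D}}{\pi^2}\,\mathcal W\Big[\,|u|+1-\frac{|u|^2}{4\sigma^2}+\tilde O\Big(\frac1{|u|}+\frac{|u|}Z\Big)\Big].\tag{22}$$

Fix $z$ with $Z\ge R^{1/3}$. Then $a^2\asymp Z^{-1}$ and $\sigma^2\asymp Z$. Integrating the explicit terms of (22) over all $\rho_1,\rho_2,x_3,\dots,x_N$, rather than over the section of $\mathcal G$, changes the result by $\tilde O(e^{-2D})$.

The weight $\mathcal W$ has total mass $(2\pi\sigma^2)^2$. Under the normalized weight, $u$ is a centred planar Gaussian with variance $2\sigma^2$ in each coordinate. Thus
$$\mathbb E|u|=\sqrt\pi\,\sigma,\qquad\mathbb E|u|^2=4\sigma^2,\qquad\mathbb E|u|^{-1}=\frac{\sqrt\pi}{2\sigma}.$$
**The correction $1-|u|^2/(4\sigma^2)$ has mean zero.** This is the cancellation that removes the term $R^2e^{-2R}$.

The integral of (22) at fixed $z$ is therefore
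$$e^{-2D}\big(8\sqrt\pi\,a^2\sigma^5+\tilde O(Z^{1/2})\big),\qquad a^2\sigma^5=D^{-1/2}Z^{3/2}(D-Z)^{1/2}e^{-2Z/D}.$$
Now integrate over $z$. Adding the range $0<Z<R^{1/3}$ to the main term costs $O(R^{5/6}e^{-2D})$. We find
$$\tau_{(12)}=16\sqrt\pi\,D^{-1/2}e^{-2D}\int_0^{D/2}Z^{3/2}(D-Z)^{1/2}e^{-2Z/D}\,dZ+\tilde O(R^{3/2}e^{-2R}).$$
The substitution $Z=Ds/2$ shows that the main term equals $\frac12J(D)$. ∎

## 6. Proofs of the main results

*Proof of Theorem 2.* Let $P_\alpha$ permute the spin variables in the same way that $f\mapsto f_\alpha$ permutes the positions. Define $\Gamma:\mathcal S\to\mathcal H_F$ by
$$\Gamma\chi=(N!)^{-1/2}\sum_\alpha\operatorname{sgn}(\alpha)\,\varphi_\alpha\otimes P_\alpha\chi.$$
This map commutes with spin rotations. By (1) and (3), $\Gamma^*\Gamma=1+O(R^{-2})$.

Put $\delta=e^{-(1+\kappa)R}$. By (1) and (11), $\|w_\beta\varphi_\alpha\|\le C\delta$ whenever $\beta\ne\alpha$. Since $(H-E)\varphi=-\sum_{\beta\ne\mathrm{id}}w_\beta\varphi$, we obtain $\|(H-E)\Gamma\|\le C\delta$ and
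$$\Gamma^*(H-E)\Gamma=\sum_\alpha\operatorname{sgn}(\alpha)\langle(H-E)\varphi,\varphi_\alpha\rangle P_\alpha=-\sum_{\alpha\ne\mathrm{id}}\operatorname{sgn}(\alpha)\,\tau_\alpha P_\alpha+O(\delta^2).$$
Proposition 10 and the identity $P_{(ij)}=2\mathbf s_i\cdot\mathbf s_j+\frac12$ give
$$\Gamma^*(H-E)\Gamma=\sum_{i<j}J(R_{ij})\big(\mathbf s_i\cdot\mathbf s_j+\tfrac14\big)+\tilde O(R^{3/2}e^{-2R}).\tag{23}$$

A vector in $\mathcal H_F$ that is orthogonal to $\operatorname{Ran}\Gamma$ is orthogonal to every $\varphi_\alpha\otimes\chi$. By (2) and (3), $H\ge E+2g$ as a form on such vectors. So the spectral projection $\Pi$ of $H|_{\mathcal H_F}$ for $(-\infty,E+g)$ has rank at most $2^N$.

The spectral theorem gives
$$\|(1-\Pi)\Gamma\|\le g^{-1}\|(H-E)\Gamma\|\le C\delta,$$
and hence
$$\|\Gamma^*(H-E)(1-\Pi)\Gamma\|\le C\delta^2.\tag{24}$$
This is the analogue of the Feshbach–Schur correction in [AS]. For our corrected states it is negligible.

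In particular $\Gamma^*\Pi\Gamma=1+O(R^{-2})$, so
$$\mathcal U=\Pi\Gamma\,(\Gamma^*\Pi\Gamma)^{-1/2}$$
is an isometry. It maps onto $\operatorname{Ran}\Pi$ by the rank bound, and it commutes with spin rotations. By (24), $\mathcal U^*(H-E)\mathcal U$ differs from (23) by $O(\delta^2+R^{1/2}e^{-2R})$. ∎

*Proof of Theorem 1.* For $N=2$, rotation invariance makes $\mathcal U^*H\mathcal U$ a scalar on the singlet space and on the triplet space. These scalars are the lowest energies in the two sectors. On these spaces $\mathbf s_1\cdot\mathbf s_2$ equals $-\frac34$ and $\frac14$ respectively. Theorem 2 gives the result. ∎

*Proof of Corollary 3.* By Theorem 2,
$$\frac{\mathcal U^*H\mathcal U-E}{J(R)}\longrightarrow\sum_{\{i,j\}\text{ an edge}}\big(\mathbf s_i\cdot\mathbf s_j+\tfrac14\big)\qquad(R\to\infty).$$
The Marshall–Lieb–Mattis theorem [LM; Ta, §2.5] states that, on a connected bipartite graph, the ground space of this operator is a single multiplet of spin $\frac12\big||A|-|B|\big|$.

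The operators on the left are rotation invariant, and their spectral projections near the limiting ground energy converge in norm. For large $R$, the ranges of these projections therefore carry the same irreducible representation. By Schur's lemma, each range is a single eigenspace, and it is the ground space. ∎
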